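\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title{Highest elementary classes and gaps in splitting patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Sq}{Sq}
\newcommand{\SP}{\mathcal{S}}
\newcommand{\LN}{\mathbf{S}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\begin{abstract}
We determine the dimensions at which a periodic system of wide gaps in the
splitting pattern of a quadratic form can end, in characteristic $0$. For a form
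in $I^k$, the least anisotropic dimension not divisible by $2^k$ is always
$2^a+2^b-2^{k-1}$ with $a\geq b\geq k$. The proof rests on a relation between the
highest elementary classes of two orthogonal grassmannians.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q$ be an anisotropic quadratic form of dimension $N$ over a field $F$ of
characteristic $0$ and let $X$ be its projective quadric. The \emph{splitting
pattern} of $q$ is the set
\[\SP(q):=\{\dim (q_L)_{\mathrm{an}}\;|\;L/F \text{ a field extension}\}.\]
The halves of the differences between its consecutive elements, read from the top,
are the higher Witt indices $i_1,i_2,\dots$ of Knebusch \cite{Kn}. Deciding which
sets occur is one of the main problems about discrete invariants of quadrics, see
\cite{Lens}.

N.\,Karpenko proved three general restrictions. With $v_2$ the $2$-adic order, one has
\begin{equation}\label{first}
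i_1\leq 2^{v_2(N-i_1)},
\end{equation}
see \cite{first}. A form in the power $I^k$ of the fundamental ideal with
$N<2^{k+1}$ has $N=2^{k+1}-2^l$ for some $l$, see \cite{holes}. Finally, for an
even-dimensional form of height at least $2$, one has
$v_2(i_1)\geq \min_{l\geq 2}v_2(i_l)-1$, see \cite{relation}. Further restrictions
come from the excellent connections of A.\,Vishik \cite{excellent}.

In this paper we show that, in all dimensions, a periodic system of gaps in
$\SP(q)$ is forced to continue upwards, and we find exactly where it can stop. For
integers $v\geq 1$ and $0\leq s<2^{v-1}$, we set
\[Z=Z(v,s):=\{x\in\ZZ\;|\;x \text{ is at distance at most } s
\text{ from a multiple of } 2^{v+1}\}.\]

\begin{thm}[\textbf{Main Theorem}]\label{main}
Let $N>2^{v+1}$ be an integer outside $Z$.
\begin{enumerate}[(i)]
\item If $q$ is anisotropic of dimension $N$ and $\SP(q)\setminus\{N\}\subset Z$, then
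\begin{equation}\label{formula}
N=2^a+2^b-2^v-\sigma\quad\text{with}\quad a\geq b>v,\quad 0\leq\sigma\leq s.
\end{equation}
If $a>b$ then, moreover, for every $v\leq e<b$ the integers
\[2^a+2^b-2^{e+2}+\sigma\quad\text{and}\quad 2^a+2^b-2^{e+1}-\sigma\]
are consecutive elements of $\SP(q)$.
\item Every integer \eqref{formula} is the dimension of such a form over a suitable field.
\end{enumerate}
\end{thm}

For each $m\in\SP(q)$, the set $\SP(q)\cap[0,m]$ is the splitting pattern of a form
in the generic splitting tower of $q$. So the theorem applies to any form whose
pattern avoids the open interval $(s,2^{v+1}-s)$: the least element of the pattern
outside $Z$, if there is one, is given by \eqref{formula}. For fixed $v$ there are only
$O((\log x)^2)$ such integers below $x$. Taking $s=0$, one gets the following
statements.

\begin{cor}
Let $q\in I^k$ with $k\geq 2$. The least element of $\SP(q)$ not divisible by $2^k$,
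if there is one, equals $2^a+2^b-2^{k-1}$ with $a\geq b\geq k$. All these values occur.
\end{cor}

\begin{cor}\label{indices}
Let $q$ be even-dimensional, of height at least $2$, and such that
$v_2(i_1)<v:=\min_{l\geq2}v_2(i_l)$. Then $i_1=2^{v-1}$ and $N=2^a+2^b-2^v$ with
$a\geq b>v$. If $a>b$, the higher Witt indices begin with
$2^{v-1},2^v,\dots,2^{b-1}$.
\end{cor}

Corollary \ref{indices} contains the inequality of \cite{relation} and gives the
dimensions in which it is an equality. For instance, the sequence of indices
$(1,2,\dots,2)$ with $l$ twos is compatible with the three restrictions above for
every $l$, but it can occur only if $l$ or $l+1$ is a power of $2$. We do not obtain
the complete list of splitting patterns. In particular, the narrower gaps
corresponding to $s\geq 2^{v-1}$ are not treated.

Our tools are the \emph{highest elementary classes} on the orthogonal grassmannians
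of $q$, introduced by A.\,Vishik in \cite{uINV}. R.\,Fino \cite{Fino} expressed their
rationality through symmetric correspondences on powers of $X$ and deduced a bound
on $i_1$. We consider these classes modulo numerical equivalence over the fields of
the generic splitting tower. The resulting invariant is a version of the
intermediate $J$-invariant of A.\,Lavrenov, P.\,Sechin and M.\,Zhykhovich \cite{LSZ},
which extends the $J$-invariant of \cite{Grass}. The new ingredient is
Proposition~\ref{key}: if the highest class of one grassmannian is not rational then,
under suitable hypotheses, neither is the highest class of a specific grassmannian
of larger subspaces. To prove it, we establish an analogue of the excellent
connections for a quadric bundle. The method of halving integral lifts of Steenrod
operations used there goes back to Rost's degree formula \cite{Mer}, to \cite{GPQ}
and to \cite{variations}.

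Section 2 collects the properties of elementary classes that we need. Section 3
contains Proposition \ref{key}. The two parts of Theorem \ref{main} are proved in
sections 4 and 5.

\section{Materials}

We set $n:=\dim X=N-2$. We write $\Ch$ for the Chow ring modulo $2$, $h$ for the
hyperplane class and $l_a$ for the class of an $a$-dimensional linear subspace of a
quadric. A class is \emph{rational} if it comes from the field of definition of the
form under consideration. The total Steenrod operation $\Sq$ satisfies
$\Sq(l_a)=l_a(1+h)^{N-1-a}$ and, for a smooth projective morphism $p$,
\begin{equation}\label{Wu}
\Sq(p_*x)=p_*\big(\Sq(x)\cdot c(-T_p)\big),
\end{equation}
see \cite[\S 61 and \S 78]{EKM}.

\subsection{Elementary classes modulo numerical equivalence}

For a smooth projective variety $W$ over a field $K$, let $\Num(W)$ be the quotient
of $\Ch(W)$ by the kernel of the pairing $\deg(xy)\in\ZZ/2$. Products, pull-backs and
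push-forwards pass to $\Num$. So does $\Sq$, by \eqref{Wu} applied to
$W\to\operatorname{Spec}K$. A cycle whose support has no point of odd degree vanishes
in $\Num(W)$.

We set $F_0=F$ and $q_0=q$. Inductively, $F_{t+1}$ is the residue field of a generic
point of the quadric of $q_t$, and $(q_t)_{F_{t+1}}\simeq\mathbb{H}\perp q_{t+1}$. The
form $q_t$ has dimension $N-2t$. By \cite{Kn}, it is anisotropic exactly when
$N-2t\in\SP(q)$.

Let $m\in\SP(q)$ with $m<N$. We set
\[w:=(N-m)/2,\qquad K:=F_w,\qquad \tau:=(N+m)/2-1.\]
Thus $q_K$ has Witt index $w$. By the motivic decomposition of an isotropic quadric
and Springer's theorem, for any smooth projective $K$-variety $W$ one has
\begin{equation}\label{Kunneth}
\Num(X_K\times W)=\bigoplus_{a<w}\big(h^a\times\Num(W)\big)\oplus\big(l_a\times\Num(W)\big).
\end{equation}
Let $G$ be the grassmannian of totally isotropic vector subspaces of dimension $w$,
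let $U$ be its tautological bundle and let $p:\PP(U)\to G$ be the projection. Pulling
back classes along $\PP(U)\to X$, we set
\[z_j:=p_*(l_{\tau-j})\in\Ch^j(G_K)\qquad(m\leq j\leq\tau),\]
and $z_j:=0$ for $j>\tau$. These are elementary classes in the sense of \cite{uINV},
and $z_\tau$ is the highest one.

The subspaces containing a given isotropic vector form a subvariety of class
$z_\tau$. Over $F_1$, this subvariety is the grassmannian $G_1$ attached to $q_1$ and
$m$. For $j<\tau$, the class $z_j$ restricts to the class $z_j$ of $G_1$.

\begin{lemma}\label{num}
The following holds in $\Num(G_K)$.
\begin{enumerate}[(i)]
\item One has $c_k(U)=0$ for $k>0$. Hence $p_*(h^k)$ is $1$ for $k=w-1$ and $0$ otherwise.
\item The product $z_m\cdots z_\tau$ is the class of a point, and the Poincar\'e
polynomial of $\Num(G_K)$ is $\prod_{j=m}^{\tau}(1+T^j)$.
\item One has $\Sq(z_j)=\sum_k\binom{j}{k}z_{j+k}$.
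\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may replace $K$ by $K(t_1,\dots,t_w)$. The space of $q$ then decomposes as
$V^+\perp V^-$, with forms $q_w\perp\langle t_1,\dots,t_w\rangle$ and
$\langle -t_1,\dots,-t_w\rangle$. Since $V^+$ is anisotropic, the projection
$U\to V^-$ is an isomorphism outside a closed subset without points of odd degree.
The classes $c_k(U)$ are supported on this subset.

(ii) The first assertion follows by restricting repeatedly to $G_1$. Let $G'$ be the
grassmannian of $w$-dimensional totally isotropic subspaces of $q_1$. By \cite{CGM},
\begin{equation}\label{decomp}
M(G_{F_1})\simeq M(G_1)\oplus M(G')(w)\oplus M(G_1)(\tau),
\end{equation}
the first summand being given by the embedding of $G_1$. As $G'_K$ has no point of
odd degree, the second assertion follows by induction on $w$.

(iii) By (i), one has $c(-T_p)=(1+h)^{-w}$ numerically. Therefore \eqref{Wu} gives
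$\Sq(z_j)=p_*\big(l_{\tau-j}(1+h)^j\big)$.
\end{proof}

\begin{defi}
Let $m<N'\leq N$ with $N'\equiv N\pmod 2$. We write $N'\rhd m$ if the class $z_j$ with
$j=(N'+m)/2-1$ is \emph{not} in the image of $\Ch(G)\to\Num(G_K)$.
\end{defi}

So $N\rhd m$ means that the highest elementary class of $G$ is not rational, even
numerically. The definition also makes sense for the possibly isotropic forms $q_t$.

\begin{lemma}\label{rules}
\leavevmode
\begin{enumerate}[(i)]
\item If $N'\leq N-2t$, the relation $N'\rhd m$ holds for $q$ if and only if it holds for $q_t$.
\item If $N'\rhd m$ then $N'\in\SP(q)$.
\item If $m<m'$ are consecutive elements of $\SP(q)$ then $m'\rhd m$.
\item Suppose that $N'\rhd m$, that $N'-2^{k+1}>m$ and that the binary digit of $2^k$
in $(N'+m)/2-1$ is zero. Then $N'-2^{k+1}\rhd m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It suffices to treat $t=1$, so $j<\tau$. A rational representative of $z_j$ on $G$
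restricts to one on $G_1$. Conversely, by the dual of \eqref{decomp}, the restriction
$\Ch(G_{F_1})\to\Ch(G_1)$ is surjective, and the same holds over $K$. By
Lemma \ref{num}(ii), it is bijective on $\Num^j$ over $K$. So if $z_j$ is rational for
$q_1$, there is $x\in\Ch^j(X\times G)$ whose restriction to the generic point of $X$ is
numerically $z_j$. The classes $l_a$ with $a<w$ have codimension at least $\tau$. Hence
\eqref{Kunneth} gives $x=\sum h^a\times y_a$ numerically, with $y_0=z_j$. By
Lemma \ref{num}(i), the rational class $p_*(h^{w-1}\cdot x|_{\PP(U)})$ equals $y_0$.

(ii) If $N'\notin\SP(q)$, the form $q_t$ of dimension $N'$ is isotropic. Its highest
class is then rational, and we apply (i).

(iii) By (i), we may assume that $N=m'$. By (ii), the classes $z_j$ with $j<\tau$ are
rational. If $z_\tau$ were rational too, then $G$ would have a zero-cycle of odd
degree, contradicting the anisotropy of $q$.

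(iv) For $j=(N'+m)/2-1$, the coefficient $\binom{j-2^k}{2^k}$ is odd. So
$z_j=\Sq^{2^k}(z_{j-2^k})$.
\end{proof}

\subsection{Rational cycles on the square of a quadric}

We refer to \cite[\S 73]{EKM} for this material. Over a splitting field, a class of
$\Ch^n(X\times X)$ is a combination of the elements $l_a\times h^a$ and
$h^a\times l_a$ with $0\leq a\leq n/2$, and possibly of $h^{n/2}\times h^{n/2}$. We call
$l_a\times h^a$ and $h^a\times l_a$ the two \emph{positions of level} $N-1-2a$. The
positions of $q_t$ are identified with the positions of $q$ of the same level.

Two positions $l_a\times h^a$ and $h^{a'}\times l_{a'}$ are \emph{linked} if there is a
relation $N'\rhd m$ such that both levels exceed $m$ and their sum is $N'+m$. The
classes of the equivalence relation generated by the links are the \emph{components}.
A \emph{shell} is an open interval between two consecutive elements of $\SP(q)$. The
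\emph{leading shell} of a component is the shell containing its highest level.

\begin{lemma}\label{links}
\leavevmode
\begin{enumerate}[(i)]
\item A class of $\Ch^n(X\times X)$ has the same coefficient at all positions of a component.
\item Let $(\mu,\mu')$ be the leading shell of a component $C$. Then $C$ contains a
position $l_a\times h^a$ with level in this shell, and there is no relation
$N'\rhd\mu$ with $N'>\mu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $l_a\times h^a$ and $h^{a'}\times l_{a'}$ be linked through $N'\rhd m$. This means
that $a,a'<w$ and $a+a'=n-j$, where $j=(N'+m)/2-1$. Multiply the given class by
$h^{w-1-a'}\times h^{w-1-a}$, pull it back to $\PP(U)\times_G\PP(U)$ and push it forward
to $G$. By \eqref{Kunneth} and Lemma \ref{num}(i), the result is numerically $z_j$ times
the sum of the two coefficients (up to a constant if $j=0$). Since it is rational,
this sum is zero.

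(ii) Let $\lambda$ be the highest level in $C$. The relation $\mu'\rhd\mu$ links a
position of $C$ of level $\lambda$ to a position of the other type and of level
$\mu+\mu'-\lambda$. A relation $N'\rhd\mu$ with $N'>\mu'$ would link the latter to a
position of level $\lambda+N'-\mu'>\lambda$.
\end{proof}

\begin{lemma}\label{projector}
Suppose that $2^\nu<N<2^{\nu+1}$ and set $\kappa:=N-1-2^\nu$. Let $0<r<i_1$ with
$\kappa+r<n/2$. Then some class of $\Ch^n(X\times X)$ contains $l_\kappa\times h^\kappa$
and does not contain $l_{\kappa+r}\times h^{\kappa+r}$.
\end{lemma}

\begin{proof}
Let $\varpi$ be the $1$-primordial cycle. Its derivatives
$\varpi_u:=\varpi\cdot(h^u\times h^{i_1-1-u})$, for $0\leq u<i_1$, are distinct minimal
rational cycles, so no two of them share a position \cite[\S 73]{EKM}. The cycle
$\varpi_0$ contains $1\times l_0$. By \cite{excellent}, the Tate motives of degrees $0$
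and $2^\nu-1$ belong to the same indecomposable summand of $M(X)$. That is,
$\varpi_0$ contains $l_\kappa\times h^\kappa$. If it contained
$l_{\kappa+r}\times h^{\kappa+r}$, then $\varpi_r$ would also contain
$l_\kappa\times h^\kappa$.
\end{proof}

\section{A relation between highest elementary classes}

\begin{prop}\label{key}
Let $m<m'$ be consecutive elements of $\SP(q)$, with $2^\nu\leq m<m'\leq N<2^{\nu+1}$. Set
\[r:=(N-m')/2,\qquad i:=(m'-m)/2,\qquad\delta:=2^{\nu+1}-N,\]
and assume that $r<i$ and that $2r<2^g\leq\delta$ for some integer $g\geq0$. Let $C$ be
the component, for the $m$-dimensional form $q_{r+i}$, of the position of type
$l\times h$ and of level $2^{\nu+1}+1-m'$. Let $(\mu,\mu')$ be its leading shell. Then
\[N\rhd m\quad\Longrightarrow\quad N\rhd\mu.\]
\end{prop}

The proof takes the whole section. We assume that $N\rhd m$, and we keep the
notation $w=r+i$, $K$, $\tau$ and $G$ attached to $m$.

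\subsection{A quadric bundle}

Let $B$ be the grassmannian of totally isotropic subspaces of dimension $r$. From
now on, $U$ denotes the tautological bundle of $B$. Let $\pi:Y\to B$ be the quadric
bundle of $U^\perp/U$. Its relative dimension is $D:=m'-2$, and we write $t$ for its
relative hyperplane class.

We fix a totally isotropic $K$-subspace $U_0$ of dimension $w$, and we let
$P\subset B_K$ be the ordinary grassmannian of $r$-dimensional subspaces of $U_0$. The
ring $\Ch(P)$ is generated by $c_1(U),\dots,c_r(U)$, with no relation in degrees up to
$i$. So there is a linear form
\[\varphi:\Ch^r(P)\to\ZZ/2\]
with $\varphi(c_r(U))=1$ which kills the products of classes of positive degree. Let
$\NN\subset\Ch(P)$ be the image of $\Ch(Y)$ under $\pi_*$ followed by restriction to
$P$. It is a graded ideal, stable under $\Sq$ by \eqref{Wu}.

The next lemma will play the role of anisotropy for the bundle $Y$.

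\begin{lemma}\label{aniso}
The form $\varphi$ vanishes on $\NN\cap\Ch^r(P)$.
\end{lemma}

\begin{proof}
For $r=0$ this is Springer's theorem. Let $r>0$ and $x\in\Ch^{D+r}(Y)$. Let
$\mathcal{F}$ be the variety of totally isotropic flags $U\subset U'$ of dimensions $r$
and $w$. By Lemma \ref{num}(ii), the class $z_m\cdots z_{m+i-2}$ has degree $1$ on the
fibres of $\PP(U'/U)\to Y$. Hence $\pi_*(x)$ is the push-forward to $B$ of
$x'\cdot z_m\cdots z_{m+i-2}$, where $x'\in\Ch^\tau(\mathcal{F})$ is obtained by pulling
$x$ back to $\PP(U'/U)$ and pushing it forward.

Since $\mathcal{F}$ is a Grassmann bundle over $G$, the class $x'$ is a sum of products
$y\beta$, with $y\in\Ch^{\tau-k}(G)$ and $\beta$ a monomial of degree $k$ in the Chern
classes of $U$. By the projection formula, such a product contributes zero if $k>r$,
and a class killed by $\varphi$ if $0<k<r$. As $\tau<2m$, the groups $\Num^\tau(G_K)$ and
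$\Num^{\tau-r}(G_K)$ are spanned by $z_\tau$ and $z_{\tau-r}$. Neither class is
rational, because $N\rhd m$ and $m'\rhd m$. So $y$ is numerically trivial for $k=0$ and
for $k=r$, and these terms contribute zero on $P$.
\end{proof}

Let $\overline{Y}_P$ be the restriction of $Y$ to $P$, over an algebraic closure of
$K$. It is a split quadric bundle. So its integral Chow group is torsion-free, and
every class of codimension less than $D/2$ is, in a unique way, a polynomial in $t$
over $\Ch(P)$. The map $\pi_*$ kills the polynomials in $t$ modulo $2$. We set
\[\kappa:=m'-1-2^\nu,\qquad\omega:=\kappa+r,\qquad\text{so that}\quad 2\omega=D-\delta.\]
For $y\in\Ch^\omega(Y)$, we define $\beta_k(y)\in\Ch^k(P)$ by
\[y|_{\overline{Y}_P}=\sum_k\beta_k(y)\,t^{\omega-k}.\]

\subsection{A computation modulo 4}

A class $f\in\Ch^{D+r}(Y\times_BY)$ acts by $f_*(x)=p_{2*}(f\cdot p_1^*x)$ and
$f^*(x)=p_{1*}(f\cdot p_2^*x)$.

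\begin{lemma}\label{mod4}
Let $f\in\Ch^{D+r}(Y\times_BY)$ be such that $f^*(1)=0$, and let $x\in\Ch^\kappa(Y)$. Then
$\varphi\big(\beta_r(f_*x)\big)=0$.
\end{lemma}

\begin{proof}
We use the algebraic cobordism $\Omega$ of \cite{LM}, with $\ZZ_{(2)}$-coefficients.
The map $\Omega\to\CH$ is surjective, and its kernel is generated by the elements of
positive dimension of the Lazard ring. The formula
\[\LN[\phi:W'\to W]:=\phi_*\,c(\phi^*T_W-T_{W'})\]
defines a ring homomorphism $\LN:\Omega(W)\to\CH(W)$. It commutes with pull-backs,
satisfies \eqref{Wu} and lifts $\Sq$, see \cite{Lev}. Its values on the elements of
positive dimension of the Lazard ring are even.

For $\tilde y\in\Omega^\omega(Y)$, the class $\pi_*\tilde y$ has negative codimension, so
$\LN(\pi_*\tilde y)$ is divisible by $2$. Let $\eta(\tilde y)\in\Ch^r(P)$ be the component
of degree $r$ of
\[\tfrac12\,\LN(\pi_*\tilde y)|_P=\tfrac12\,\pi_*\big(\LN(\tilde y)\,c(-T_\pi)\big)|_P
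\pmod 2.\]
If $\tilde y$ vanishes in $\Ch(Y)$, it is a combination of classes of $\Omega(Y)$ with
coefficients on which $\LN$ is even, so $\eta(\tilde y)\in\NN$. By Lemma \ref{aniso}, we
obtain a homomorphism $\varphi\eta:\Ch^\omega(Y)\to\ZZ/2$.

For lifts $\tilde f$ and $\tilde x$, the classes $\tilde f_*(\tilde x)$ and
$\tilde x\cdot\tilde f^*(1)$ have the same push-forward to $B$. Hence
$\varphi\eta(f_*x)=\varphi\eta(x\cdot f^*(1))=0$. It remains to prove that
\begin{equation}\label{geometric}
\varphi\eta(y)=\varphi(\beta_r(y))\qquad\text{for all }y\in\Ch^\omega(Y).
\end{equation}
Any $y$ is a sum of classes of the two kinds considered below. Note that
$r<2^{\nu-1}$. If $\xi_1,\dots,\xi_r$ are the Chern roots of $U$, then
\begin{equation}\label{tangent}
c(-T_\pi)=(1+2t)(1+t)^{-N}\prod_j\big((1+t)^2-\xi_j^2\big).
\end{equation}

\smallskip
\emph{First case: $y=\beta t^{\omega-k}$, with $\beta$ a polynomial of degree $k$ in the
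Chern classes of $U$.} Then $\eta(y)$ is the component of degree $r$ of
$\Sq(\beta)\cdot\theta$, where
\[\theta=\tfrac12\,\pi_*\big((t+t^2)^{\omega-k}\,c(-T_\pi)\big).\]
Both sides of \eqref{geometric} vanish if $k>r$, so let $k\leq r$. Since
$\sum_u\pi_*(t^u)=2\prod(1-\xi_j^2)$, the class $\theta$ is a symmetric function of the
$\xi_j^2$. Modulo $2$, its components of positive degree are squares, so they do not
contribute to $\varphi\eta(y)$. Its constant term is
$\binom{-d-2}{d}\equiv\binom{2d+1}{d}$, with $d=2^\nu-1-r+k$. This number is odd exactly
when $d+1$ is a power of $2$, that is, when $k=r$. This proves \eqref{geometric}.

\smallskip
\emph{Second case: $y$ vanishes on $\overline{Y}_P$.} We choose the lift $\tilde y$ in the
Brown--Peterson summand $BP(Y)$ of $\Omega(Y)$, for which
$BP/(2,v_1,v_2,\dots)=\Ch$ and $v_k$ has dimension $2^k-1$, see \cite{VY}. The restriction
of $\tilde y$ to $\overline{Y}_P$ lies in the ideal $(2,v_1,v_2,\dots)$. Therefore
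\[\tfrac12\,\LN(\tilde y)|_{\overline{Y}_P}\equiv\sum_{k\geq0}\Sq(y_k)\pmod 2,
\qquad\text{for some }y_k\in\Ch^{\omega+2^k-1}(\overline{Y}_P).\]
The class $\pi_*(y_k)$ has codimension $r+2^k-2^\nu$, which is negative for $k<\nu$ and
larger than $r$ for $k>\nu$. Hence $\eta(\tilde y)=\pi_*(y_\nu)$, and it suffices to show
that $\pi_*(y_\nu)\in\NN$.

In $\Ch(Y)$, one has $\Sq^j(y)=0$ for $j>\omega$ and $\Sq^\omega(y)=y^2$. So the part of
codimension at least $2\omega$ of $\LN(\tilde y)$ can be written as $\hat y^2+2T$, with
$T\in\CH(Y)$ and $\hat y$ the image of $\tilde y$ in $\CH(Y)$. On $\overline{Y}_P$, the class
$\hat y^2$ is divisible by $4$. Thus $T$ agrees there with $\sum\Sq(y_k)$, modulo $2$, in
codimensions at least $2\omega$. The rational class
\[\gamma:=\sum_{2k\leq r}c_k(U)^2(1+t)^{\delta-2k}\]
has no component of codimension larger than $\delta=D-2\omega$. Consequently
\[\pi_*\Big(\gamma\sum_k\Sq(y_k)\Big)=\pi_*(\gamma T)|_P\in\NN.\]
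We now work modulo $\Ch^{>r}(P)$. Since $D+r<2^{\nu+1}$, identity \eqref{tangent} allows
us to replace $\gamma$ by $c(-T_\pi)(1+t)^{-2r}$. We write
$(1+t)^{-2r}=\Sq\big(\sum_j a_jt^j\big)$. By \eqref{Wu}, and because $\NN$ is stable under
the inverse of $\Sq$, we get in degree $r$
\begin{equation}\label{relation}
\pi_*(y_\nu)+\sum_{k<\nu}a_{2^\nu-2^k}\,\pi_*\big(t^{2^\nu-2^k}y_k\big)\in\NN.
\end{equation}
From $\sum a_j(t+t^2)^j=(1+t)^{-2r}$ and $\mathrm{d}(t+t^2)=\mathrm{d}t$, the coefficient
$a_j$ is the residue of $(1+t)^{-2r}(t+t^2)^{-j-1}\mathrm{d}t$. So $a_j=\binom{2j+2r}{j}$.

Let $g\leq k<\nu$ and $j=2^\nu-2^k$. As $2r<2^k$, the binary digit of $2^k$ is $1$ in $j$
and $0$ in $2j+2r$. Hence $a_j=0$. Let now $k<g$. Then $2^{k+1}\leq\delta$, so $y_k$ has
codimension less than $D/2$ and is a polynomial in $t$. Hence
$\pi_*(t^{2^\nu-2^k}y_k)=0$. Thus \eqref{relation} reduces to $\pi_*(y_\nu)\in\NN$.
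\end{proof}

\subsection{Proof of Proposition \ref{key}}

Suppose that $N\rhd\mu$ does not hold. We construct a rational cycle for $q_w$ whose
coefficients are not constant on $C$, contradicting Lemma \ref{links}(i).

We number the positions as on the fibres of $Y$. The position defining $C$ is then
$l_\kappa\times t^\kappa$. We set $\rho:=(m'-\mu)/2$ and $i':=(\mu'-\mu)/2$. By
Lemma \ref{links}(ii), the component $C$ contains a position $l_k\times t^k$ with
$\rho-i'\leq k\leq\rho-1$. Note that $\rho-i'\geq i>0$. Let $K'\supset K$ and $G'$ be the
field and the grassmannian attached to $\mu$. The symbols $z_j$ now denote the
elementary classes of $G'$, the highest one being $z_{\mu+\rho-1+r}$.

\smallskip
\emph{Step 1: a relative correspondence.} There is no relation $N'\rhd\mu$ with
$N'<m'$ and $N'\neq\mu'$. Indeed, such an $N'$ belongs to $\SP(q)$ by
Lemma \ref{rules}(ii), so $\mu'<N'\leq m$, which is excluded by Lemmas \ref{links}(ii)
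and \ref{rules}(i). Together with our assumption, this provides $\zeta\in\Ch(G')$ with
\begin{equation}\label{zeta}
\zeta=z_{\mu+\rho-1+r}\prod_{\substack{\mu\leq j\leq\mu+\rho-2\\ j\neq\mu+i'-1}}z_j
\qquad\text{in }\Num(G'_{K'}).
\end{equation}
Let $\mathcal{F}'$ be the variety of flags $U\subset U'$ with $U\in B$ and $U'\in G'$. We
set $u_1:=\rho-1-k$ and $u_2:=i'-1-u_1$; both are nonnegative. Let $f_0$ be the
push-forward of $\zeta\cdot(t^{u_1}\times t^{u_2})$ under
\[\PP(U'/U)\times_{\mathcal{F}'}\PP(U'/U)\longrightarrow Y\times_BY.\]
The fibres of $\mathcal{F}'\to B$ have dimension $\sum_{j=\mu}^{\mu+\rho-1}j$, so $f_0$ has
codimension $D+r$. Since $u_2<\rho-1$, one has $f_0^*(1)=0$.

If $r=0$, let $\varepsilon\in\Ch^D(Y\times_BY)$ be the diagonal. If $r>0$, we apply
Lemma \ref{projector} to the generic fibre of $Y$, which is anisotropic with first Witt
index $i>r$, and we extend the resulting class to $\varepsilon\in\Ch^D(Y\times_BY)$. On
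every fibre, $\varepsilon$ contains $l_\kappa\times t^\kappa$ and, if $r>0$, it does not
contain $l_\omega\times t^\omega$. The fibre over a $K$-point of $P$ is the quadric of
$i\mathbb{H}\perp q_w$. By Lemma \ref{links}(i) for $q_w$, the class $\varepsilon$ therefore
also contains $l_k\times t^k$. We set $f:=\varepsilon\circ f_0$. As $\varepsilon^*(1)$ is a
constant, one has $f^*(1)=0$.

\smallskip
\emph{Step 2: a cycle for $q_w$.} Let $X_w$ be the quadric of $q_w=U_0^\perp/U_0$. To
$U\in P$ and $[u]\in X_w$, we attach the subspace $\PP\big((U_0+Ku)/U\big)$ of the fibre of
$Y$ over $U$. This defines a correspondence $\alpha$ over $P$ from $P\times X_w$ to $Y|_P$.
On the fibres, $\alpha_*(h^a)=t^{a+i}$ and $\alpha_*(l_a)=l_{a+i}$. Applying $\varphi$ to the
component of degree $r$ in $\Ch(P)$ of
$\alpha^t\circ f\circ\alpha\in\Ch(P)\otimes\Ch(X_w\times X_w)$, we obtain a class
$\bar f\in\Ch^{m-2}(X_w\times X_w)$ defined over $K$. Its coefficient at the position
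$l_a\times t^a$ is
\begin{equation}\label{coefficient}
\varphi\,\pi_*\big(f_*\alpha_*(h^{a-i})\cdot\alpha_*(l_{a-i})\big).
\end{equation}

\smallskip
\emph{Step 3: the coefficient for $a=\kappa$ is $0$.} The class $\alpha_*(h^{\kappa-i})$ has
codimension $\kappa<D/2$. It is therefore a polynomial in $t$ and in the Chern classes
of $U$, hence the restriction of some $x\in\Ch^\kappa(Y)$. With $\beta_j:=\beta_j(f_*x)$, the
coefficient \eqref{coefficient} equals $\varphi\big(\sum_{j\leq r}\beta_j\theta_{r-j}\big)$,
where $\theta_j=\pi_*\big(t^{\kappa+j}\alpha_*(l_{\kappa-i})\big)\in\Ch^j(P)$ and
$\theta_0=1$. The terms with $0<j<r$ are killed by $\varphi$. If $r>0$ then $\beta_0=0$,
because $\varepsilon_*$ kills $t^\omega$ on the fibres. So the coefficient is
$\varphi(\beta_r)$, which vanishes by Lemma \ref{mod4}.

\smallskip
\emph{Step 4: the coefficient for $a=k$ is $1$.} By the definition of $f$, the argument
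of $\varphi$ in \eqref{coefficient} is the push-forward of $\zeta A_1A_2$ along
$\mathcal{F}'|_P\to P$, where $A_1$ and $A_2$ are the push-forwards from $\PP(U'/U)$ of
\[t^{u_1}\cdot\alpha_*(h^{k-i})\qquad\text{and}\qquad
t^{u_2}\cdot\varepsilon^*\alpha_*(l_{k-i}).\]
Since $u_1+k=\rho-1$, one has $A_1=1$. Since $\varepsilon$ contains $l_k\times t^k$, the class
$\varepsilon^*\alpha_*(l_{k-i})$ is, on each fibre, the class of a $k$-dimensional linear
subspace. As $k-u_2=\rho-i'$, the class $A_2$ restricts to $z_{\mu+i'-1}$ on the fibres of
$\mathcal{F}'|_P\to P$. It is defined over $K'$, so we may replace $\zeta$ by the right-hand
side of \eqref{zeta}.

We represent $z_{\mu+\rho-1+r}$ by the condition $x_0\in U'$, for an isotropic vector $x_0$
not orthogonal to $U_0$. In $\mathcal{F}'|_P$, this condition defines a smooth subvariety of
the expected codimension. It lies over
$P':=\{U\in P\;|\;U\subset x_0^\perp\}$, whose class is $c_r(U)$ modulo $2$. Its fibres over
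$P'$ are the grassmannians of $(\rho-1)$-dimensional totally isotropic subspaces of forms
of dimension $m'-2$. On such a fibre, the product of $A_2$ and of the remaining factors
of \eqref{zeta} is $z_\mu\cdots z_{\mu+\rho-2}$, the class of a point. Hence the
push-forward of $\zeta A_1A_2$ is $c_r(U)$, and the coefficient is $1$.

\smallskip
Both positions belong to $C$, so Proposition \ref{key} is proved.\qed

\section{Proof of the first part of Main Theorem}

Let $q$ be as in Theorem \ref{main}(i). All elements of $\SP(q)$ have the parity of $N$.
Replacing $s$ by $s-1$ if necessary, we may assume that $s\equiv N\pmod 2$. Then
$N-1\notin Z$. We define $\nu>v$ by $2^\nu<N<2^{\nu+1}$.

The set $Z$ is a union of intervals of length $2s$. Elements of different intervals are
at distance at least $2^{v+1}-2s>2^v$, and $Z$ is disjoint from $Z+2^v$.

\begin{lemma}\label{below}
If $N'\rhd m$, with $N'<N$ and $N'-m>2s$, then $2^{v+1}$ divides $N'+m$.
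\end{lemma}

\begin{proof}
One has $N'-m>2^v$. Let $j=(N'+m)/2-1$, so that $j+1\equiv u\pmod{2^v}$ with $|u|\leq s$.

If $u>0$, the digit of $2^{v-1}$ in $j$ is zero. By Lemma \ref{rules}(iv) and (ii), we get
$N'-2^v\in\SP(q)$, although this integer is outside $Z$.

If $u<0$, the remainder of $j+1$ modulo $2^v$ exceeds $2^{v-1}$. The lowest nonzero digit
of $j+1$ is a zero digit of $j$, so Lemma \ref{rules}(iv) allows us to remove it. We repeat
this until the remainder is $2^{v-1}$, which lowers $N'$ by less than $2^v$. We obtain
$N''\in\SP(q)$ with $N''<N$ and $N''+m\equiv2^v\pmod{2^{v+1}}$. So $N''\notin Z$, again a
contradiction.
\end{proof}

We set $M_e:=N+2^v-2^{e+1}$ for $e\geq v-1$. Thus $M_{v-1}=N$.

\begin{lemma}\label{top}
Suppose that $N\rhd\mu$, that $N-\mu>2^v$, and that no element of $\SP(q)\cap[N-2^v,N)$
lies in $(\mu,\mu+2s]$. Let $e\geq v$.
\begin{enumerate}[(i)]
\item If $N-\mu>2^e$ then $2^{e+1}$ divides $N+2^v+\mu$.
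\item If $M_e>\mu$ then $M_e\rhd\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j=(N+\mu)/2-1$. Suppose that the digit of $2^k$ in $j$ is zero and that
$2^{k+1}<N-\mu$. Then $N-2^{k+1}\rhd\mu$, so $N-2^{k+1}\in Z$. As $N\notin Z$, this forces
$k<v$. Lemma \ref{below} then gives $j+1\equiv2^k\pmod{2^v}$. So the digit of $2^{v-1}$ is
zero as well, and the same congruence for this digit shows that $k=v-1$. On the other
hand, one of the lowest $v$ digits of $j$ is zero, since $2^{v+1}$ does not divide $N+\mu$.
Hence $j\equiv-1-2^{v-1}\pmod{2^e}$ whenever $N-\mu>2^e$. This is (i).

If $M_e>\mu$ then $N-\mu>2^e$, so $(M_{e-1}+\mu)/2-1\equiv-1-2^{e-1}\pmod{2^e}$ by (i). The
digit of $2^{e-1}$ in this integer is zero and $M_e=M_{e-1}-2^e$. So (ii) follows from
Lemma \ref{rules}(iv), by induction on $e$.
\end{proof}

\begin{lemma}\label{start}
One has $N=A-2^v-\sigma$, with $A$ divisible by $2^{v+1}$ and $0\leq\sigma\leq s$, and the
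following statement holds for $e=v$:
\begin{itemize}
\item[$(*_e)$] $2^{e+1}$ divides $A$, the integers $m_e:=A-2^{e+2}+\sigma$ and
$M_e=A-2^{e+1}-\sigma$ are consecutive in $\SP(q)$, and $N\rhd m_e$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m=N-2i_1$. If $m<2^\nu$, then $|N-i_1-2^\nu|<i_1$, so $N-i_1=2^\nu$ by \eqref{first}.
This would give $N=2^{\nu+1}-m\in Z$. Hence $m\geq2^\nu$, and Proposition \ref{key} applies
with $m'=N$ and $r=g=0$. We obtain $N\rhd\mu$, where $(\mu,\mu')$ is the leading shell of a
component $C$ for $q_{i_1}$ containing the level $2^{\nu+1}+1-N\notin Z$.

Consider a link for $q_{i_1}$. By Lemma \ref{below}, either both of its levels lie in one
interval of $Z$, or their sum is divisible by $2^{v+1}$. So all the levels of $C$ are
outside $Z$. It follows that $\mu$ and $\mu'$ lie in different intervals of $Z$, and
Lemma \ref{top} applies.

By Lemma \ref{links}(ii), the only integer $N'<N$ with $N'\rhd\mu$ is $\mu'$. So
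Lemma \ref{top}(ii) gives $\mu'=M_v$ and $\mu\geq M_{v+1}$. Since $M_v\in Z$, we can write
$N=A-2^v-\sigma$ with $2^{v+1}\mid A$ and $|\sigma|\leq s$. By Lemma \ref{top}(i), one has
$\mu\equiv\sigma\pmod{2^{v+1}}$. Together with $M_{v+1}\leq\mu<M_v-2s$, this gives $\mu=m_v$
and $\sigma\geq0$.
\end{proof}

Note that $2^\nu<A\leq2^{\nu+1}$.

\begin{lemma}\label{step}
If $(*_e)$ holds and $2^\nu+2^{e+1}<A<2^{\nu+1}$, then $(*_{e+1})$ holds.
\end{lemma}

\begin{proof}
As $2^{e+1}$ divides $A$, one has $A\geq2^\nu+2^{e+2}$, so $m_e\geq2^\nu$. For $m=m_e$ and
$m'=M_e$, one has
\[r=2^e-2^{v-1}<2^e-\sigma=i\qquad\text{and}\qquad 2r<2^{e+1}\leq2^{\nu+1}-A<\delta.\]
So Proposition \ref{key} provides a shell $(\mu,\mu')$ with $\mu'\leq m_e$ and $N\rhd\mu$. By
Lemma \ref{links}(ii), the only integer $N'\leq m_e$ with $N'\rhd\mu$ is $\mu'$. Lemma
\ref{top} applies, because $N-2^v\geq M_e>\mu+2s$.

Since $N-\mu>N-m_e>2^{e+1}$, Lemma \ref{top}(i) gives
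$\mu\equiv\sigma-A\equiv m_e\pmod{2^{e+2}}$. Hence $\mu\leq m_e-2^{e+2}=m_{e+1}$. In particular
$\mu<M_{e+1}\leq m_e$, so Lemma \ref{top}(ii) gives $\mu'=M_{e+1}$ and then
$\mu\geq M_{e+2}=m_{e+1}-2\sigma$. Therefore $\mu=m_{e+1}$. Finally $N-\mu>2^{e+2}$, so
$2^{e+3}$ divides $N+2^v+\mu=2A-2^{e+3}$ by Lemma \ref{top}(i). That is, $2^{e+2}$ divides $A$.
\end{proof}

We can now conclude. If $A=2^{\nu+1}$, then \eqref{formula} holds with $a=b=\nu$. Suppose that
$A<2^{\nu+1}$. Then $(*_e)$ implies that $A\geq2^\nu+2^{e+1}$. Starting from Lemma
\ref{start}, we apply Lemma \ref{step} as long as this inequality is strict. The process
stops at some $e=b-1$ with $A=2^\nu+2^b$ and $v<b<\nu$, and $(*_e)$ holds for all
$v\leq e<b$. This proves Theorem \ref{main}(i).

For Corollary \ref{indices}, it remains to add that, when $s=0$, the element $M_v=N-2^v$ of
$\SP(q)$ is the largest element of $Z$ below $N$. So $i_1=2^{v-1}$.

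\section{Proof of the second part of Main Theorem}

The examples are subforms of differences of two Pfister forms. Let $a\geq b>v$ and
$0\leq\sigma\leq s$. Over a rational function field, we take Pfister forms $\theta$,
$\pi_1$ and $\pi_2$, of dimensions $2^{v-1}$, $2^{a-v+1}$ and $2^{b-v+1}$, whose slots are
distinct variables. We write $\pi_k=\langle1\rangle\perp\pi_k'$ and we set
\[\psi:=\theta\otimes(\pi_1'\perp-\pi_2').\]
Up to sign, the diagonal coefficients of $\psi$ are distinct square-free monomials. So
$\psi$ is anisotropic, of dimension $2^a+2^b-2^v$. It is Witt equivalent to
$\theta\pi_1\perp-\theta\pi_2$.

Let $L$ be an extension over which $\psi$ is isotropic. If $\theta\pi_1$ or $\theta\pi_2$ is
hyperbolic over $L$, then $\dim(\psi_L)_{\mathrm{an}}$ is $0$, $2^a$ or $2^b$. Otherwise, by
the linkage theorem of R.\,Elman and T.\,Y.\,Lam \cite{EL}, the Witt index of
$\theta\pi_1\perp-\theta\pi_2$ over $L$ is a power of $2$, and it exceeds $2^{v-1}$. In both
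cases, $2^{v+1}$ divides $\dim(\psi_L)_{\mathrm{an}}$.

Let $q$ be a subform of $\psi$ of codimension $\sigma$. If $q_L$ is isotropic then so is
$\psi_L$, and the dimensions of their anisotropic parts differ by at most $\sigma$. Hence
every element of $\SP(q)$ other than $\dim q=2^a+2^b-2^v-\sigma$ lies in $Z$.
Theorem \ref{main} is proved.

\end{document}
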